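\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\hg}{\hat g}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sgn}{sgn}

\title[Root dynamics near a cusp]{Dynamics of real polynomial root sets near a cusp: the Pearcey$_\beta$ line ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

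\begin{abstract}
We apply many times, to a polynomial with real roots, a randomized derivative in which the terms of the Leibniz rule receive i.i.d.\ weights of mean $1$ and variance $2/\beta$. When two groups of roots merge, the limiting density has a cubic root cusp. For Hermitian random matrices, which correspond to $\beta=2$, such cusps are described by the Pearcey process. For general $\beta$, the existence of a local limit has remained open.

We construct, for every $\beta>0$, a line ensemble Pearcey$_\beta$, and we prove that it is the limit at the cusp, for general initial roots and general weights. This covers the $\beta$-corners processes. We also prove that Dyson Brownian motion converges to the same ensemble when a gap closes, with a polynomial rate. The proof rests on the monotonicity of the roots of a weighted derivative, which we turn into a local $L^1$ stability estimate.
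\end{abstract}

\maketitle

\section{Introduction}

Let $P_N$ be a polynomial with real roots $a_1\le\dots\le a_N$, whose empirical measure tends to a probability measure $\mu$. We fix $\beta>0$ and a positive random variable $w$ with finite moments of all orders, such that
$$\E w=1,\qquad \operatorname{Var}w=2/\beta .$$
The \emph{randomized derivative} of $\prod_j(z-x_j)$ is the polynomial
$$\sum_j w_j\prod_{\ell\ne j}(z-x_\ell),$$
where the $w_j$ are independent copies of $w$. We iterate this operation on $P_N$, with new weights at each step. For Gamma weights, the successive root sets form the $\beta$-corners process with top row $(a_j)$. For $\beta=1,2,4$, they are then the spectra of the minors of an invariant random matrix: see \cite{GM,GN}. The macroscopic evolution of these roots is described in \cite{GN}.

The counterpart of this dynamics in continuous time is Dyson Brownian motion,
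\begin{equation}\label{DBM}
d\lambda_j=\sqrt{2/\beta}\,dB_j+\sum_{k\neq j}\frac{ds}{\lambda_j-\lambda_k},\qquad \lambda_j(0)=a_j .
\end{equation}
By \cite{CL}, this system has a unique strong solution with $\lambda_1\le\dots\le\lambda_N$, for every $\beta>0$ and every initial condition.

In both models, three generic behaviors of the limiting density occur: the bulk, the square root edges, and the cubic root cusps which appear when a gap closes. The first two have known local limits for every $\beta$. In the bulk, one finds the Sine$_\beta$ and bead processes \cite{VV,NV}. At an edge, one finds the Airy$_\beta$ process and line ensemble \cite{RRV,GXZ,HZ}. Recently, Bourgade and Huang \cite{BHu} studied the characterization of these limits by loop equations, and Huang, Xu and Xu \cite{HXX} proved dynamical edge universality for Dyson Brownian motion and $\beta$-corners processes, for all $\beta>0$.

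Much less is known at a cusp. For $\beta=2$, the limit is the determinantal Pearcey process of Br\'ezin and Hikami \cite{BH} and Tracy and Widom \cite{TW}. It has been obtained for general initial data \cite{CP,CNV}, for Wigner-type matrices \cite{EKS} and for tilings \cite{OR,HYZ}. For $\beta=1$, Cipolloni, Erd\H{o}s, Kr\"uger and Schr\"oder \cite{CEKS} proved cusp universality for real symmetric Wigner-type matrices, at a single time. For other values of $\beta$, we know of no earlier proof that a limit exists, even at one time and for the simplest initial condition.

In this article, we solve this problem for all $\beta>0$ and at the level of trajectories. The starting point is a theorem of Galligo, Najnudel and Vu \cite[Theorem 2.1]{GNV}: for fixed positive weights, the roots of the weighted derivative are increasing functions of the initial roots. They deduce that, on the real line, the macroscopic limit does not depend on how $\mu$ is sampled. We show that the same monotonicity gives independence from the sampling at the scale of individual roots near a cusp. Comparing systems of different sizes then produces the limit.

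In Section \ref{s2}, we give a local form of the monotonicity, and we relate the weighted derivative to \eqref{DBM}. In Section \ref{s3}, we define a class of initial conditions leading to a cusp. In Section \ref{s4}, we state and prove the main result, Theorem \ref{main}. In Section \ref{s5}, we discuss the origin and the limits of the method. Section \ref{s6} contains examples and questions.

\section{Monotonicity and diffusive properties of one step}\label{s2}

We call \emph{state} a rational function
$$G(z)=\kappa+\sum_{j\in I}\frac1{x_j-z},$$
where $\kappa\ge0$, $I$ is a finite interval of $\Z$ (the labels), and the points $x_j$ are real and nondecreasing in $j$. Its counting function is
$$\cN(u)=\min I-1+\#\{j\in I:x_j\le u\}.$$
Given positive weights, we put
$$S(z)=\kappa+\sum_{j\in I}\frac{w_j}{x_j-z}.$$
One \emph{step} keeps $\kappa$ and replaces the points by the roots of $S(z)\prod_j(z-x_j)$, labelled in nondecreasing order from $\min I$. For $\kappa=0$, this is the randomized derivative, and the last label is lost (the chain stops if no point is left). For $\kappa>0$, the new points are the eigenvalues of $\diag(x)+\kappa^{-1}\psi\psi^{T}$, where $\psi_j=\sqrt{w_j}$. Since $S$ increases between its poles, the new state satisfies
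\begin{equation}\label{step}
G^+=G-S'/S,\qquad \cN^+(u)=\cN(u)-\mathbf 1_{S(u)<0}\quad\text{for almost all }u.
\end{equation}

The next lemma is a local version of \cite[Theorem 2.1]{GNV}, proven by the same argument. It allows us to replace the distant points by a constant.

\begin{lemma}\label{mono}
Let $J\subset I$ be an interval of labels. Let $U\subset\R$ be an interval such that $x_j$ is to the left of $U$ for $j<\min J$, and to its right for $j>\max J$. Consider a second state, with labels $J$, points $\tilde x_j$ and constant $\tilde\kappa$, and use the same weights for both. If
$$\tilde x_j\ge x_j\quad(j\in J),\qquad \tilde\kappa\le\kappa+\sum_{j\notin J}\frac{w_j}{x_j-u}\quad(u\in U),$$
then $\tilde\cN^+\le\cN^+$ almost everywhere on $U$. If both assumptions are reversed, so is the conclusion.
\end{lemma}

\begin{proof}
For $u\in U$, we have $\tilde\cN(u)\le\cN(u)$. If the inequality is strict, we conclude by \eqref{step}. Otherwise, $x_j$ and $\tilde x_j$ are on the same side of $u$ for each $j\in J$, and then $1/(\tilde x_j-u)\le1/(x_j-u)$. Hence $\tilde S(u)\le S(u)$, and \eqref{step} applies again. The reversed case is identical.
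\end{proof}

When $\kappa$ is large, a step is close to a translation. For $x\in\R^n$, $h\geq1$ and $|a|\le h/2$, we write
\begin{equation}\label{V}
X=\diag(x),\qquad V=\frac{\psi\psi^T}{h+a}-\frac{\mathrm{Id}}h .
\end{equation}
The eigenvalues of $X+V$ are obtained by one step with $\kappa=h+a$, followed by a translation by $-1/h$. With $c_\beta=1/\beta-1/2$, we define
$$Q_\varphi(x)=\frac12\sum_{j,k}\frac{\varphi(x_j)-\varphi(x_k)}{x_j-x_k}+c_\beta\sum_j\varphi'(x_j),$$
the quotient being $\varphi'(x_j)$ if $x_j=x_k$.

\begin{lemma}\label{taylor}
If $\Phi$ is smooth and $\varphi=\Phi'$ is bounded with its first two derivatives, then
$$\E\Tr\Phi(X+V)-\Tr\Phi(X)=h^{-2}\Big(Q_\varphi(x)-a\sum_j\varphi(x_j)\Big)+O\big(h^{-3}(n+|a|)^3\|\varphi\|_{C^2}\big).$$
\end{lemma}

\begin{proof}
We use the usual formulas for the derivatives of $s\mapsto\Tr\Phi(X+sV)$ in terms of divided differences. At $s=0$, the first two derivatives are
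$$\sum_j\varphi(x_j)V_{jj}\quad\text{and}\quad\sum_{j,k}\frac{\varphi(x_j)-\varphi(x_k)}{x_j-x_k}V_{jk}^2 .$$
For any $s$, the third one is at most a constant times $\|\varphi''\|_\infty\sum|V_{ij}V_{jk}V_{ki}|$, the entries being taken in an eigenbasis of $X+sV$. This sum is at most $\|V\|_{HS}^3$, whose expectation is $O(n^3h^{-3})$. Finally, $\E V_{jj}=-ah^{-2}+O(a^2h^{-3})$, and up to $O(|a|h^{-3})$, $\E V_{jk}^2$ equals $h^{-2}$ for $j\ne k$ and $(2/\beta)h^{-2}$ for $j=k$.
\end{proof}

\begin{lemma}\label{diffusion}
Fix a nondecreasing $x\in\R^n$ and $a\in\R$. Iterate the translated step \eqref{V}, attach the $k$-th configuration to the time $kh^{-2}$, and interpolate linearly. When $h\to\infty$, this process converges in law, locally uniformly in time, to $(\lambda_j(s)-as)_j$, where $\lambda$ solves \eqref{DBM} from $x$.
\end{lemma}

\begin{proof}
A symmetric polynomial in the eigenvalues of a matrix is a polynomial in its entries. Hence the transition operator $\Pi_h$ preserves the finite-dimensional space of symmetric polynomials of degree at most $m$, and on this space it is analytic in $1/h$. At a point with distinct coordinates, the eigenvalues of $X+V$ have the expansion $x_j+V_{jj}+\sum_{k\ne j}V_{jk}^2/(x_j-x_k)+\cdots$. We deduce that $\Pi_h=\mathrm{Id}+h^{-2}\mathcal L+O(h^{-3})$ on this space, where
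$$\mathcal L=\frac1\beta\sum_j\partial_j^2+\sum_j\Big(\sum_{k\ne j}\frac1{x_j-x_k}-a\Big)\partial_j .$$
By the Markov property and It\^o's formula, the expectations of products of symmetric polynomials, taken at finitely many times, converge to those of the claimed limit. These are all the mixed moments of the vector obtained by permuting the coordinates at random, independently at each time. They determine the limiting law, which has Gaussian tails because $\sum_j\lambda_j^2$ is a squared Bessel process.

For tightness, let $p$ be a power sum. On a bounded time interval, its increment in one step has $L^4$ norm $O(h^{-1})$, and the conditional mean of this increment has $L^4$ norm $O(h^{-2})$. Burkholder's inequality gives $\E|p(s)-p(s')|^4=O(|s-s'|^2)$ for $s,s'\in h^{-2}\Z$. We conclude by Kolmogorov's criterion, since the ordered points are continuous functions of the first $n$ power sums.
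\end{proof}

\section{Sampling a cusp}\label{s3}

We now describe, in microscopic units, the states which develop a cusp at the origin at time $0$, when they are started at time $-T$. We fix $q\ge500$. The parameter $L$ is always assumed to be large. Implicit constants may depend on $q$, on the law of $w$ and on the order of the moments considered, but on nothing else.

\begin{definition}\label{adm}
A pair $(G,T)$, where $G$ is a state, is \emph{$L$-admissible} if:
\begin{enumerate}[(i)]
\item $G$ has no zero and no pole in $\{|z|\le TL^{16}\}$, and $x_0<0<x_1$;
\item $h:=G(0)\ge L^{300}$, $L^{300}\le T\le L^q$, and $Th^2$ is an integer;
\item the function $\gamma:=h-h^2/G$ satisfies
$$|T\gamma(T\zeta)-T\zeta-\zeta^3|\le L^{-300}\qquad(|\zeta|\le L^{16}).$$
\end{enumerate}
\end{definition}

The integrality condition is harmless. Replacing $T$ by $\lfloor Th^2\rfloor/h^2$ changes the error in (iii) by $O(L^{16}h^{-2})$, and in our applications the inequalities hold with room to spare.

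We put $\delta=h^{-2}$. We start the chain from $G$ at time $-T$, make one step every $\delta$ units of time, and translate the points by $-1/h$ after each step. This defines $x_j(t)$, $G_t$, $S_t$ and $\cN_t$ for $t\in\delta\Z$, $t\ge-T$, and
\begin{equation}\label{Gstep}
G_{t+\delta}(z)=(G_t-S_t'/S_t)(z+1/h).
\end{equation}
Times are in $\delta\Z$ unless otherwise stated, and trajectories are interpolated linearly.

\subsection*{Characteristics}
By (iii), $\gamma(T\zeta)=\zeta+O(L^{-252})$. By Rouch\'e's theorem, for $|g|\le L^{16}/2$ there is a unique $\zeta(g)$ in the disc of (iii) with $\gamma(T\zeta(g))=g$. It is holomorphic in $g$, it is real for real $g$, and it preserves the upper half-plane $\C^+$. We put
$$\hg=G(T\zeta(g))=\frac{h^2}{h-g},\qquad z_t(g)=T\zeta(g)-(t+T)g .$$
Then $z_{t+\delta}+1/h=z_t+1/\hg$. By (iii) and Cauchy's estimate,
\begin{equation}\label{cubic}z_t(g)=-g^3-tg+e(g),\qquad |e(g)|+|e'(g)|\le L^{-200}\quad(|g|\le L^{16}/4),
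\end{equation}
where $e$ does not depend on $t$ and is real on the real axis.

\subsection*{The phase}
For $z\in\C^+$, we define
$$\Theta_t(z)=\int_\R\Im\frac1{u-z}\;\cN_t(u)\,du+(\kappa-h)\Im z .$$
Its boundary values are $\pi\cN_t$, and $d\Theta_t=\Im((G_t-h)\,dz)$. The bounded harmonic function $\arg S_t$ has boundary values $\pi\mathbf 1_{S_t<0}$. Hence, by \eqref{step},
\begin{equation}\label{Tstep}
\Theta_{t+\delta}(z)=(\Theta_t-\arg S_t)(z+1/h).
\end{equation}
We will compare $\Theta_t(z_t(g))$ with
$$\theta_t(g)=\Theta_{-T}(T\zeta(g))-(t+T)h^2\Im(h/\hg+\log\hg).$$
Differentiating in $g$ gives $d\theta_t=\Im((\hg-h)\,dz_t(g))$, and $\theta_t(0)=0$. Since $\hg-h=g+O(|g|^2/h)$, we get from \eqref{cubic}
\begin{equation}\label{theta}
\theta_t(g)=-\Im\big(\tfrac34g^4+\tfrac12tg^2\big)+O(1)\qquad(|t|\le 2L,\ |g|\le L^{16}/4).
\end{equation}

\subsection*{The limit shape}
For $t\in\R$ and $z\in\C^+$, the equation $g^3+tg+z=0$ has no real root. By continuity from $t=0$, it has exactly one root $\fg_t(z)$ in $\C^+$. We put
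$$\vartheta_t=-\Im\big(\tfrac34\fg_t^4+\tfrac12t\fg_t^2\big),\qquad\text{so that}\quad d\vartheta_t=\Im(\fg_t\,dz).$$
Both functions extend continuously to the real axis, and $|\fg_t(z)|\lesssim|z|^{1/3}+|t|^{1/2}$. For $r>0$ and $u\in\R$,
\begin{equation}\label{scaling}
\fg_{r^2t}(r^3z)=r\fg_t(z),\qquad\vartheta_{r^2t}(r^3z)=r^4\vartheta_t(z),\qquad\vartheta_0(u)=\tfrac{3\sqrt3}8\sgn(u)|u|^{4/3}.
\end{equation}

\section{Statement and proof of the main theorem}\label{s4}

We consider families $(x_j(t))$ of continuous paths, indexed by $j\in\Z$. For an integer $A\geq1$, let $d_A$ be the Prokhorov distance between the laws of the restrictions of two families to $|j|\le A$, $|t|\le A$, for the uniform norm. Convergence in law means convergence for every $d_A$. Paths which are not defined on this window are set to zero.

\begin{theorem}\label{main}
For every $\beta>0$, there is a random family $\cP^\beta=(\cP^\beta_j)_{j\in\Z}$ of continuous functions on $\R$, nondecreasing in $j$, whose law depends only on $\beta$, with the following properties.

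\smallskip
\noindent{\rm(1)} The chains started from $L$-admissible pairs converge in law to $\cP^\beta$ when $L\to\infty$.

\smallskip
\noindent{\rm(2) Randomized derivatives.} Assume that the empirical measure $\mu_N$ of the roots of $P_N$ tends weakly to $\mu$, which is not a Dirac mass. Put
$$m(z)=\int\frac{d\mu(x)}{x-z},\qquad f=-1/m,$$
and define $m_N,f_N$ in the same way from $\mu_N$. Let $\omega\in\R$ have a neighborhood which contains no root of $P_N$ for large $N$, and assume that $m(\omega)>0$ and $f''(\omega)=0$. Then $f_N''$ has a zero $\omega_N$ tending to $\omega$. Evaluating all functions at $\omega_N$, put
$$k_N=\Big\lfloor\frac N{f_N'}\Big\rfloor,\qquad\sigma_N=\frac{(f_N'''/6)^{1/4}}{N^{3/4}m_N^{3/2}f_N'},\qquad h_N=N\sigma_Nm_N .$$
Let $n_N$ be the number of roots of $P_N$ below $\omega$, and let $\lambda^{(k)}_i$ be the $i$-th smallest root of the $k$-th randomized derivative of $P_N$. Then the paths
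$$x_j(t)=\frac1{\sigma_N}\Big(\lambda^{(k)}_{n_N+j}-\omega_N-\frac k{Nm_N}\Big),\qquad k=k_N+th_N^2,$$
converge in law to $\cP^\beta$.

\smallskip
\noindent{\rm(3) Dyson Brownian motion.} Let $\lambda$ solve \eqref{DBM}. Let $\omega\in(a_n,a_{n+1})$ be the point where $s_3=0$, with $s_r=\sum_j(a_j-\omega)^{-r}$. Assume that, for some $\varepsilon>0$,
\begin{equation}\label{lindeberg}
\max_j\,(a_j-\omega)^{-4}\le N^{-\varepsilon}s_4 .
\end{equation}
With $\sigma=s_4^{1/4}/s_2$, put
$$x_j(t)=\frac{\lambda_{n+j}(s)-\omega+s_1s}{\sigma},\qquad s=\frac1{s_2}+\sigma^2t .$$
Then $d_A(x,\cP^\beta)\le CN^{-c}$, where $c>0$ depends only on $\varepsilon$, and $C$ only on $A,\beta,\varepsilon$.

\smallskip
\noindent{\rm(4)} The family $(-\cP^\beta_{1-j})_{j}$ has the same law as $\cP^\beta$. Almost surely, locally uniformly in $t$,
$$\cP^\beta_j(t)\sim\sgn(j)\Big(\frac{8\pi|j|}{3\sqrt3}\Big)^{3/4}\qquad(|j|\to\infty).$$
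\end{theorem}

We call $\cP^\beta$ the \emph{Pearcey$_\beta$ line ensemble}. In (2), the case $m(\omega)<0$ follows by reflection.

\subsection{Lemmas}
We fix an $L$-admissible pair and use the scales
$$M=L^{1/50},\qquad\rho=M^{1/4},\qquad B=M^6,\qquad R=L^{27},\qquad R_1=L^{45}.$$
We denote by $t_0$ the last time of $\delta\Z$ which is at most $-L$. An event holds \emph{with high probability} if its probability is $1-O(L^{-p})$ for every $p$. We use two standard inequalities, valid for $p\ge2$. The first is the Marcinkiewicz--Zygmund inequality, $\|\sum_j(w_j-1)c_j\|_p\lesssim(\sum_j|c_j|^2)^{1/2}$. The second is (see \cite{RX})
\begin{equation}\label{smooth}
\|Y+\xi\|_p^2\le\|Y\|_p^2+(p-1)\|\xi\|_p^2\qquad\text{if }\E[\xi\mid Y]=0 .
\end{equation}

The first lemma says that $G_t$ is almost constant along a characteristic. The estimate improves when the characteristic is far from the points.

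\begin{lemma}\label{char}
Let $g\in\C^+$ with $|g|\le L^{16}/4$. Write $z_t=z_t(g)$ and $\eta_t=\Im z_t$, and let $t_*$ be a time with $\eta_{t_*}\ge L^{-20}$. Let $\tau$ be a stopping time, and let $d_t$ be deterministic numbers such that
$$\eta_t\le d_t\le h\eta_t/\Im g,\qquad\min_j|x_j(t)-z_t|\ge d_t\quad\text{for }t<\tau\wedge t_* .$$
Put $\Lambda=\sum_{-T\le t<t_*}\delta\Im g/d_t$. For $0<\alpha\le\eta_{t_*}\Im g$ and $p\ge2$,
$$\PP\Big(\max_{t\le\tau\wedge t_*}\eta_t|G_t(z_t)-\hg|>\alpha\Big)\lesssim\Big(\frac{\Lambda+\sqrt\Lambda}{\alpha}\Big)^p .$$
If $d_t=\eta_t$ and $\tau=\infty$, the same bound holds for $\PP(\max_{t\le t_*}|\Theta_t(z_t)-\theta_t(g)|>C\alpha)$, with a suitable constant $C$.
\end{lemma}

\begin{proof}
Let $u_t=G_t(z_t)-\hg$, so that $u_{-T}=0$. Let $\tau'$ be the minimum of $\tau$, $t_*$ and the first time when $\eta_t|u_t|>\alpha$. We fix $t<\tau'$, condition on the past, and drop the index $t$. We put
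$$z'=z+1/\hg,\qquad\eta'=\Im z'=\eta-\delta\Im g,\qquad a=\Im g/\eta .$$
Since $|u|\le\Im g$, we have $\Im G(z)\le3\Im g$. Moreover, $|z'-z|\lesssim1/h$ is negligible compared with $\eta$. Hence, on the segment $[z,z']$,
$$|G|\asymp h,\qquad\sum_j|x_j-\cdot|^{-r}\lesssim ad^{2-r}\quad(r=2,3,4).$$
We also have $ad\le h$ by assumption.

Let $W=S-G$, and evaluate functions at $z'$ unless otherwise indicated. Then $\|W\|_p\lesssim\sqrt a$ and $\|W'\|_p\lesssim\sqrt a/d$. We have the identity
$$\frac{S'}S=\frac{G'}G+\xi-\frac{\xi W}S,\qquad\xi=\frac{W'}G-\frac{G'W}{G^2},$$
where $\xi$ is centered and $\|\xi\|_p\lesssim\sqrt a/(dh)$.

We claim that $\|\xi W/S\|_p\lesssim\delta a/d$. On the event $|W|\le|G|/2$, this follows from H\"older's inequality. The complementary event has probability $O((\delta a)^r)$ for every $r$. On it, we use $|\xi W/S|\le|\xi|+2/\eta'$, which holds because $|S'|\le\Im S/\eta'$ and $|G'|\le\Im G/\eta'$. This is enough, since $(\delta a)^2d/\eta\le a/(h^3\eta)\le1$.

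By Taylor's formula, $G(z')-\hg=u+G'/\hg+O(\delta a/d)$, and $G(z')-\hg=u+O(a/h)$. Inserting these estimates in \eqref{Gstep}, we get
$$u_{t+\delta}=Ku-\xi+r,\qquad K=1+\frac{G'}{\hg\,G},\qquad\|r\|_p\lesssim\frac{\delta a}d .$$
Since $\eta-\eta'=\Im\hg/|\hg|^2$,
$$\eta'|K|-\eta\le\frac1{|\hg|}\Big(\frac{\Im G}{|G|}-\frac{\Im\hg}{|\hg|}\Big)\lesssim\delta\,(|u|+a/h).$$
Thus $\eta'|K|\le(1+\epsilon_t)\eta$, with $\epsilon_t=C\delta(\alpha+\Im g/h)/\eta_t^2$. We have $\sum_t\epsilon_t\lesssim1$, because
\begin{equation}\label{sum}
\sum_{t<t_*}\frac\delta{\eta_t^2}\le\frac1{\eta_{t_*}\Im g}.
\end{equation}
With $b_t=\delta\Im g/d_t$, we also have $\|\eta'\xi\|_p^2\lesssim b_t$ and $\|\eta'r\|_p\lesssim b_t$. By \eqref{smooth}, the norms $v_t=\|\eta_{t\wedge\tau'}u_{t\wedge\tau'}\|_p$ satisfy
$$v_{t+\delta}\le\big((1+\epsilon_t)^2v_t^2+Cb_t\big)^{1/2}+Cb_t .$$
By induction, $v_{t_*}\lesssim\sqrt\Lambda+\Lambda$. Markov's inequality gives the first claim.

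For the second claim, we use \eqref{Tstep} and the estimates
\begin{align*}
\Theta_t(z')-\Theta_t(z)&=-\Im(h/\hg)+\Im(u/\hg)+O(\delta a),\\
\arg S(z')&=\arg\hg+\Im\big((u+W)/\hg\big)+O\big(\delta(|u|^2+a+|W|^2)\big).
\end{align*}
They show that the increment of $\Theta_t(z_t)-\theta_t(g)$ is $-\Im(W/\hg)+O(\delta(|u|^2+a+|W|^2))$. This difference vanishes at time $-T$. We sum the increments up to $\tau'$. The first terms form a martingale, whose maximum has $L^p$ norm $O(\sqrt\Lambda)$ by Burkholder's inequality. The sum of the $\delta|u|^2$ is at most $\alpha$ by \eqref{sum}. The remaining sum has $L^p$ norm $O(\Lambda)$. Markov's inequality and the first claim complete the proof.
\end{proof}

The second lemma says that no point enters or crosses the middle of the gap before the time $-L$.

\begin{lemma}\label{gap}
Let $\ell(t)=|t|(B+\log|t|)$. With high probability, $x_0(t)<-\ell(t)$ and $x_1(t)>\ell(t)$ for all $t\in[-T,t_0]$.
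\end{lemma}

\begin{proof}
Let $\tau$ be the first time when the statement fails. By (i), $\tau>-T$. For each real $s\geq -T$ of the form $-L-n$, with $n\ge0$ an integer, we consider the two characteristics
$$g=\pm(B+\log|s|)+i|s|^{-3/5},$$
and we let $t_*$ be the last time of $\delta\Z$ which is at most $s$. For $t\le s$, \eqref{cubic} gives
\begin{equation}\label{geom}
\eta_t\asymp|t|\Im g,\qquad\ell(t)-|\Re z_t|=|t|\log\frac{|t|}{|s|}+O(B^3).
\end{equation}
Notice that $\eta_t\gtrsim L^{2/5}=M^{20}$ is much larger than $B^3=M^{18}$, and that $|t|\log(|t|/|s|)\ge|t|-|s|$. We can then apply Lemma \ref{char} with
$$d_t=\max(\eta_t,\,|t|-|s|-CB^3)\gtrsim1+|t|-|s|,\qquad\alpha=\eta_{t_*}\Im g\asymp|s|^{-1/5}.$$
We get $\Lambda\lesssim|s|^{-3/5}\log L$, so $(\Lambda+\sqrt\Lambda)/\alpha\lesssim L^{-1/10}\log L$. There are $O(L^q)$ characteristics. Hence, with high probability, all of them satisfy
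\begin{equation}\label{good}
|G_t(z_t)-\hg|\le\Im g\qquad(t\le\tau\wedge t_*).
\end{equation}

Let $t<\tau\wedge t_0$, choose $s\in[t,t+1)$ as above, and suppose that \eqref{good} holds at time $t$. A point within distance $\eta_t$ of $\Re z_t$ would give $\Im G_t(z_t)\ge1/(2\eta_t)$. This is impossible, since $\eta_t\Im g\lesssim L^{-1/5}$. By \eqref{geom}, we deduce
$$x_0(t)<-\ell(t)-\eta_t/2,\qquad x_1(t)>\ell(t)+\eta_t/2 .$$
By interlacing, $x_1(t+\delta)\ge x_1(t)-1/h>\ell(t+\delta)$.

For $x_0$, put $u=-\ell(t)$ and use the characteristic with the minus sign. We have $|x_j-z_t|\le5|x_j-u|$ for all $j$. Hence $\sum_j(x_j-u)^{-2}\lesssim1$ and $|G_t(u)-G_t(z_t)|\lesssim1$. In particular $G_t(u)\ge h/2$, and the conditional probability that $S_t(u)\le0$ is $O(h^{-p})$ for every $p$. If $S_t(u)>0$, the new point with label $0$ is to the left of $u$, so $x_0(t+\delta)<-\ell(t+\delta)$. A union bound over the at most $L^qh^2$ steps shows that $\tau>t_0$ with high probability.
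\end{proof}

\begin{lemma}\label{rigid}
There is a constant $C$ such that, with high probability, for all $t\in[t_0,M]$,
\begin{align}
|G_t(z)-h-\fg_t(z)|&\le C\rho/\Im z&&\text{if }z\in\C^+,\ |z|\le10R_1,\ \Im z\,\Im\fg_t(z)\ge\rho,\label{law}\\
|\pi\cN_t(u)-\vartheta_t(u)|&\le C\rho&&\text{if }u\in\R,\ |u|\le5R_1 .\label{count}
\end{align}
\end{lemma}

\begin{proof}
In the region of \eqref{law}, we have $|\fg_t(z)|\le C_0L^{15}$ for some constant $C_0$. Hence $\Im z\gtrsim L^{-15}$, and $\Im\fg_t(z)\gtrsim L^{-45}$.

We take a net of mesh $L^{-200}$ in $\{g\in\C^+:|g|\le C_0L^{15}\}$. For $g$ in the net, let $t_*$ be the last time in $[-T,M]$ such that $\eta_t\Im g\ge\rho/2$, if there is one. We apply Lemma \ref{char} with $d_t=\eta_t$ and $\alpha=\rho/2$. Here $\Lambda\le\log(\eta_{-T}/\eta_{t_*})\lesssim\log L$. With high probability, for all $g$ in the net and $t\le t_*$, we get
$$\eta_t|G_t(z_t)-\hg|+|\Theta_t(z_t)-\theta_t(g)|\lesssim\rho .$$

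Given $(t,z)$ as in \eqref{law}, choose $g$ in the net within $L^{-200}$ of $\fg_t(z)$. By \eqref{cubic}, $|z_t(g)-z|\lesssim L^{-170}$, so $t\le t_*$. Between these two points, $|G_t'|\lesssim L^{15}/\Im z$ and $|G_t-h|\lesssim L^{15}$. Using $\hg=h+g+O(L^{30}/h)$ and \eqref{theta}, we obtain \eqref{law}. In the same region, we also obtain
\begin{equation}\label{phase}
|\Theta_t(z)-\vartheta_t(z)|\lesssim\rho .
\end{equation}

Now let $H:\C^+\to\C^+$ be holomorphic, and let $u\in\R$ not be an atom of its Nevanlinna measure. Then
\begin{equation}\label{herglotz}
\Big|\int_0^y\Re H(u+i\eta)\,d\eta-y\Re H(u+iy)\Big|\lesssim y\Im H(u+iy).
\end{equation}
Indeed, by the Nevanlinna representation, this reduces to the elementary inequality
$$\Big|\arctan\frac yv-\frac{yv}{v^2+y^2}\Big|\lesssim\frac{y^2}{v^2+y^2}\qquad(v\ne0).$$
For $|u|\le5R_1$, the quantity $y\Im\fg_t(u+iy)$ tends to $0$ with $y$. By \eqref{scaling}, it has order $R_1^{4/3}$ for $y=R_1$. We can then choose $y\le R_1$ for which it equals $\rho$. We apply \eqref{herglotz} to $G_t-h$ and to $\fg_t$. The two integrals are $\Theta_t(u+iy)-\pi\cN_t(u)$ and $\vartheta_t(u+iy)-\vartheta_t(u)$. By \eqref{law} and \eqref{phase}, we get \eqref{count} outside the points $x_j(t)$, and then everywhere, because $\cN_t$ is monotone and $\vartheta_t$ is continuous.
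\end{proof}

So far, the counting function is known up to a power of $L$. The next lemma uses monotonicity to compare individual points.

\begin{lemma}\label{couple}
Let $x$ and $y$ be the chains started from two $L$-admissible pairs with the same value of $h$. Drive them by the same weights, indexed by time and label. With probability $1-O(M^{-3/4})$,
$$\sum_{|j|\le M}|x_j(t)-y_j(t)|\lesssim\frac1M\qquad\text{for all }|t|\le M .$$
In particular, $d_A(x,y)\lesssim M^{-3/4}$ for $A\le M-1$.
\end{lemma}

\begin{proof}
For $t\in[t_0,M]$, put $\eta_t=M(M^2-t)$, so that $\fg_t(i\eta_t)=iM$. We fix a smooth function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. We define
$$p_t(u)=\frac{\eta_t}{u^2+\eta_t^2},\qquad\varphi_t(u)=p_t(u)\chi(u/R),\qquad\Delta_t=\int\varphi_t\,|\cN^x_t-\cN^y_t|\,du .$$
Let $\tau$ be the first time $t\ge t_0$ when \eqref{law} or \eqref{count} fails for one of the chains. We first prove that, on the event $t<\tau$,
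\begin{equation}\label{drift}
\E[\Delta_{t+\delta}\mid\mathcal F_t]\le\Big(1+\frac{C\delta\rho}{\eta_t^2}\Big)\Delta_t+C\delta\rho\,\eta_tL^{-3},
\end{equation}
where $\mathcal F_t$ denotes the past. We fix such a $t$ and drop it from the notation.

\emph{Step 1: the distant points.}
Let $J=\{j:-R_1<x_j\le R_1\}$. By \eqref{count} and \eqref{scaling}, we have $|J|\lesssim L^{60}$. For the same reason, every $j\in J$ is a label of $y$, with $|y_j|\le2R_1$, and the points of both chains with labels outside $J$ have modulus at least $R_1/2$. For $j\in J$, we put
$$\overline x_j=\max(x_j,y_j),\qquad\underline x_j=\min(x_j,y_j),\qquad\nu=\sum_{j\in J}\mathbf 1_{[\underline x_j,\overline x_j)} .$$
The function $\nu$ is supported in $[-2R_1,2R_1]$, and it equals $|\cN^x-\cN^y|$ on $[-3R,3R]$. By \eqref{count}, it is $O(\rho)$.

Let $U^x(z)=\sum_{j\in J}1/(x_j-z)$ and $H^x=G^x-U^x$, and similarly for $y$. By \eqref{law} at the point $iR_1$,
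$$\sum_{j\notin J}x_j^{-2}\lesssim\frac{\Im G^x(iR_1)}{R_1}\lesssim L^{-30}.$$
Hence $H^x$ varies by $O(RL^{-30})=O(L^{-3})$ on the disc $|z|\le3R$, and so does $H^y$. At the point $iR$, both $G^x-G^y$ and $U^x-U^y$ are $O(\rho/R)$. With $b=H^x(0)-h\in\R$, we deduce
\begin{equation}\label{far}
H^x(z),\ H^y(z)=h+b+O(L^{-3})\qquad(|z|\le3R).
\end{equation}
Moreover, $|b|\lesssim|G^x(iR)-h|+|J|/R+1\lesssim L^{33}$.

Let $H^x_w$ and $H^y_w$ be obtained from $H^x$ and $H^y$ by inserting the weights of the current step. Let $\epsilon$ be the maximum of $|H^x_w-h-b|$ and $|H^y_w-h-b|$ on $[-3R,3R]$. It is independent of $(w_j)_{j\in J}$. We have $\|H_w^x(0)-H^x(0)\|_p\lesssim L^{-15}$, and the variation of $H^x_w$ on this interval is $O(R\sum_{j\notin J}w_jx_j^{-2})$. The same holds for $y$. Hence $\|\epsilon\|_p\lesssim L^{-3}$ for every $p$.

\emph{Step 2: monotonicity.}
Let $\epsilon'=\min(\epsilon,h/4)$. We consider two states with labels $J$. The first has points $\overline x$ and constant $h+b-\epsilon'$. The second has points $\underline x$ and constant $h+b+\epsilon'$. Assume that $\epsilon\le h/4$. By Lemma \ref{mono}, the new counting functions of both $x$ and $y$ lie between those of these two states, on $[-3R,3R]$. If $\Phi$ is a primitive of $\varphi_{t+\delta}$, we get, with the notation \eqref{V},
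$$\Delta_{t+\delta}\le\Tr\Phi(\overline X+\overline V)-\Tr\Phi(\underline X+\underline V).$$
The event $\epsilon>h/4$ has probability $O(h^{-4})$, and on it both sides are $O(\rho)$ by \eqref{step}.

We apply Lemma \ref{taylor} conditionally on $\epsilon$. Its error term is $O(h^{-3}L^{180})=O(\delta L^{-120})$ in expectation. Replacing $\varphi_{t+\delta}$ by its expansion at time $t$ costs $O(\delta^2|J|^2)$, which is smaller. Hence
\begin{equation}\label{D}
\E[\Delta_{t+\delta}\mid\mathcal F_t]-\Delta_t\le\delta\Big(\mathcal D_\varphi+\E[\epsilon]\sum_{j\in J}\big(\varphi(x_j)+\varphi(y_j)\big)+O(L^{-120})\Big),
\end{equation}
where, for a function $f=f_t(u)$,
$$\mathcal D_f=Q_f(\overline x)-Q_f(\underline x)+\int(\partial_tf-bf')\,\nu\,du .$$
The sum over $J$ in \eqref{D} is at most $\Im G^x(i\eta)+\Im G^y(i\eta)\lesssim M\le\eta$. It remains to estimate $\mathcal D_\varphi=\mathcal D_p-\mathcal D_{p-\varphi}$.

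\emph{Step 3: the Poisson kernel.}
Define $\overline U$ and $\underline U$ from $\overline x$ and $\underline x$. Since $p(u)=\Im(1/(u-i\eta))$ and $\partial_t\eta=-M$, a direct computation gives
$$\mathcal D_p=-\Im\Big[(\overline U-\underline U)\Big(\frac{\overline U+\underline U}2+b-iM\Big)+c_\beta(\overline U-\underline U)'\Big](i\eta).$$
Now $\overline U+\underline U=U^x+U^y$. By \eqref{far} and \eqref{law}, the second factor of the product is therefore $O(\rho/\eta)$. On the other hand, at the point $i\eta$,
$$|\overline U-\underline U|\le\frac1\eta\int p\,\nu,\qquad|(\overline U-\underline U)'|\le\frac2{\eta^2}\int p\,\nu .$$
Since $\int p\,\nu\le\Delta+O(\rho\eta/R)$, we obtain
$$|\mathcal D_p|\lesssim\rho\eta^{-2}\Delta+\rho\eta L^{-3}.$$

\emph{Step 4: the cutoff.}
The function $f=p-\varphi$ vanishes on $[-R,R]$, and $\eta\le R$. Hence
$$|f^{(r)}(u)|\lesssim\eta(R+|u|)^{-2-r}\quad(r\le2),\qquad|\partial_tf(u)|\lesssim\eta(R+|u|)^{-2}.$$
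Each partial derivative of $Q_f$ is $O(|J|\,\|f''\|_\infty)$, and $\sum_j(\overline x_j-\underline x_j)=\int\nu\lesssim\rho R_1$. We deduce
$$|\mathcal D_f|\lesssim\rho\eta\,\big(|J|R_1R^{-4}+R^{-1}+|b|R^{-2}\big)\lesssim\rho\eta L^{-3}.$$
This proves \eqref{drift}.

\emph{Step 5: conclusion.}
By Lemmas \ref{gap} and \ref{rigid}, the following $\mathcal F_{t_0}$-measurable event has high probability: $\tau>t_0$, and $\cN^x_{t_0}=\cN^y_{t_0}=0$ on $[-LB,LB]$. On this event,
$$\Delta_{t_0}\lesssim\rho\,\frac{\eta_{t_0}}{LB}\lesssim\rho M^{-5}.$$
Summing over $t\in[t_0,M]$, we have
$$\sum_t\frac{\delta\rho}{\eta_t^2}\lesssim\frac\rho{M^4}\le1,\qquad\sum_t\delta\rho\,\eta_tL^{-3}\lesssim\frac{\rho M}L\le\rho M^{-5}.$$
We stop the process at $\tau$, and we apply the maximal inequality for nonnegative supermartingales to \eqref{drift}. Since $\tau>M$ with high probability,
$$\PP\Big(\max_{t_0\le t\le M}\Delta_t>M^{-4}\Big)\lesssim\rho M^{-1}=M^{-3/4}.$$
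For $|t|\le M$, we have $\varphi_t\gtrsim M^{-3}$ on $[-M^3,M^3]$. By \eqref{count} and \eqref{scaling}, this interval contains $x_j(t)$ and $y_j(t)$ for all $|j|\le M$. Hence $\sum_{|j|\le M}|x_j(t)-y_j(t)|\lesssim M^3\Delta_t$, which proves the lemma.
\end{proof}

\subsection{End of proof of Theorem \ref{main}}

\emph{Construction of the limit.}
For $i\ge1$, let $T_i=2^i$. We place $T_i^2/2$ points at each of the two positions $\pm T_i^{3/2}$, the positive labels being on the right. Let $\cR^i$ be the solution of \eqref{DBM} started from these points at time $-T_i$. Let $\cR^{i,h}$ be the chain started from the same points, with $\kappa=h$. Its initial state is $h+F$, where
$$F(T_i\zeta)=\frac\zeta{1-\zeta^2/T_i},\qquad\gamma=F-\frac{F^2}{h+F}.$$
The error in (iii) is then $O(L^{80}/T_i+T_iL^{32}/h)$. Hence, after rounding $T_i$, the pair is $L$-admissible as soon as $L^{400}\le T_i\le L^q$ and $h\ge T_i^2$.

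We apply Lemma \ref{couple} with $L_i=T_i^{1/400}$, $M_i=L_i^{1/50}$ and $q=500$. For large $i$, we get
\begin{equation}\label{cauchy}
d_A(\cR^{i,h},\cR^{i+1,h})\lesssim M_i^{-3/4}\qquad(h\ge T_{i+1}^2,\ A\le M_i-1).
\end{equation}
By Lemma \ref{diffusion}, $\cR^{i,h}$ converges in law to $\cR^i$ when $h\to\infty$. Hence \eqref{cauchy} also holds for $\cR^i$ and $\cR^{i+1}$. The $M_i$ grow geometrically and the Prokhorov metric is complete, so $\cR^i$ converges in law. We define $\cP^\beta$ as its limit. Its law depends only on $\beta$, and
\begin{equation}\label{rate}
d_A(\cR^i,\cP^\beta)\lesssim M_i^{-3/4}\qquad(A\le M_i-1).
\end{equation}

\emph{Proof of (1).}
Let $x$ be started from an $L$-admissible pair with parameter $h$. Choose $i$ such that $L^{100}\le T_i<2L^{100}$. Then $h\ge T_i^2$. Both $x$ and $\cR^{i,h}$ are $L^{1/5}$-admissible, with $5q$ in place of $q$. By Lemma \ref{couple}, for fixed $A$ and large $L$,
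\begin{equation}\label{toref}
d_A(x,\cR^{i,h})\lesssim L^{-3/1000}.
\end{equation}
For any fixed large $i_0\le i$, \eqref{cauchy} and \eqref{rate} now give
$$d_A(x,\cP^\beta)\lesssim L^{-3/1000}+M_{i_0}^{-3/4}+d_A(\cR^{i_0,h},\cR^{i_0}).$$
We let $L\to\infty$, which implies $h\to\infty$, and then $i_0\to\infty$.

\emph{Proof of (2).}
The function $f$ maps $\C^+$ to itself and is real analytic near $\omega$. It is not affine, because $\mu$ is not a Dirac mass. Its Nevanlinna representation then shows that $f'(\omega)>0$ and $f'''(\omega)>0$. Since $f_N\to f$ uniformly in a complex neighborhood of $\omega$, the zero $\omega_N$ exists.

The points $(a_j-\omega_N)/\sigma_N$, with $\kappa=0$, form the state $G(z)=N\sigma_Nm_N(\omega_N+\sigma_Nz)$. We have $G(0)=h_N$ and
$$\gamma(z)=\frac{h_N^2}{N\sigma_N}\big(f_N(\omega_N+\sigma_Nz)-f_N(\omega_N)\big).$$
Let $T=N/(h_N^2f_N'(\omega_N))$. Then $h_N\asymp N^{1/4}$, $T\asymp N^{1/2}$ and $\sigma_NT\asymp N^{-1/4}$. By the choice of $\sigma_N$, the Taylor coefficients of $\gamma$ of orders $1,2,3$ are $T^{-1},0,T^{-4}$. Hence, for a small constant $c>0$,
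$$T\gamma(T\zeta)=T\zeta+\zeta^3+O(N^{-1/4}|\zeta|^4)\qquad(|\zeta|\le cN^{1/4}).$$
After rounding $Th_N^2$ to $k_N$, the pair is $L$-admissible with $L=N^{1/2000}$ and $q=1001$. The associated chain is the one in the statement, so (1) applies.

\emph{Proof of (3).}
Put $T=s_2/\sqrt{s_4}$ and $D=s_4^{1/4}\min_j|a_j-\omega|$. By \eqref{lindeberg}, $D\ge N^{\varepsilon/4}$. Moreover $D^2\le T\le\sqrt N$, the second inequality being Cauchy--Schwarz. The numbers $b_j=(a_j-\omega)/(\sigma T)$ satisfy
$$\sum_jb_j^{-2}=T,\qquad\sum_jb_j^{-3}=0,\qquad\sum_jb_j^{-4}=1,\qquad|b_j|\ge D .$$
We consider the state with points $Tb_j$ and constant $\kappa=h-\sigma s_1$, for large $h$, and with Gamma weights. It is equal to $h+F$, where, for $|\zeta|\le D/2$,
$$TF(T\zeta)=\sum_j\Big(\frac1{b_j-\zeta}-\frac1{b_j}\Big)=T\zeta+\zeta^3+O(|\zeta|^4/D).$$
Since $\gamma\to F$ when $h\to\infty$, the pair is $L$-admissible for all large $h$, with $L=D^{1/400}$ and $q=\max(500,800/\varepsilon)$. By Lemma \ref{diffusion} and Brownian scaling, the chain converges, when $h\to\infty$, to the process $x$ of the statement. We let $h\to\infty$ in \eqref{toref} and use \eqref{rate}. This bounds $d_A(x,\cP^\beta)$ by a negative power of $L$, and then of $N$.

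\emph{Proof of (4).}
The symmetry holds for each $\cR^i$, and then for the limit. By \eqref{count}, with high probability, $x=\cR^{i,h}$ satisfies $\vartheta_t(x_j(t))=\pi j+O(M_i^{1/4})$ for $|j|,|t|\le M_i$. We let $h\to\infty$ and use \eqref{rate}. With probability $1-O(M_i^{-3/4})$, each $\cP_j^\beta(t)$ with $|j|,|t|\le M_i/2$ is within distance $1$ of a point $u$ such that $\vartheta_t(u)=\pi j+O(M_i^{1/4})$. By the Borel--Cantelli lemma, this holds almost surely for all large $i$. We use it for $M_i/4\le|j|\le M_i/2$, and these ranges cover all large $|j|$. Finally, by \eqref{scaling}, $\vartheta_t(u)\sim\vartheta_0(u)$ when $|u|\to\infty$, locally uniformly in $t$. This gives the stated equivalent. \qed

\section{Discussion}\label{s5}

Several ingredients of the proof come from earlier work. Lemma \ref{mono} is adapted from \cite{GNV}. The corresponding comparison principle for Dyson Brownian motion is classical \cite[Section 4.3]{AGZ}. Deducing an $L^1$ estimate from monotonicity, by considering the maximum and the minimum of two solutions, goes back to the theory of conservation laws: see Crandall and Tartar \cite{CT}.

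Local laws along characteristics were developed for general $\beta$ by Huang and Landon \cite{HL}. Adhikari and Huang \cite{AH} used them to exclude outliers, and Lemmas \ref{char}--\ref{rigid} follow this approach. The idea of following the difference of two coupled systems along a characteristic is due to Bourgade \cite{Bo}, and our quantity $\Delta_t$ is an analogue of his observable for finite differences. A comparison starting in the distant past is also used by Huang and Zhang \cite{HZ} to characterize the Airy$_\beta$ line ensemble.

The geometry of the cusp enters through the bound on $\Delta_{t_0}$. A characteristic which reaches the cusp at time $0$ was, long before, above the middle of a gap much wider than its own height. Two counting functions agree exactly in this gap, so their discrepancies elsewhere carry little weight. The constants $b\pm\epsilon'$ in Lemma \ref{couple} allow the two systems to have different sizes and different macroscopic profiles. This is what gives the existence of the limit. No estimate on level repulsion is needed, which is why the proof covers $\beta<1$.

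We have not optimized the exponents. We also do not obtain a formula for the law of $\cP^\beta$. For $\beta=2$, the system $\cR^i$ is the Gaussian unitary ensemble with a two-valued external source. At a fixed time, $\cP^2$ is therefore the Pearcey point process of \cite{BH,TW}, up to normalization.

\section{Examples and prospective}\label{s6}

\subsection{Minors of invariant matrices}
Let $\mu$ be uniform on the union of two disjoint compact intervals, and let $P_N$ have no root between them. The function $m$ has one zero in the gap. Between this zero and the right end of the gap, $m$ is positive and $f''$ increases from $-\infty$ to $+\infty$. Part (2) of Theorem \ref{main} applies at the zero of $f''$. With Gamma weights and $\beta=1,2,4$, it describes the spectra of the minors of an invariant real, complex or quaternionic matrix, on a window of order $N^{-3/4}$ and for a range of sizes of order $N^{1/2}$.

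\subsection{No macroscopic gap}
Part (3) does not require a gap in the limiting measure. Let $N=2n$, and take the initial points $\pm(j/n)^{1/(r+1)}$ for $1\le j\le n$. They sample a density proportional to $|x|^r$ on $[-1,1]$. For $r>3$, we have $\omega=0$ and $s_4\asymp N$, and \eqref{lindeberg} holds for large $N$ with any $\varepsilon<1-4/(r+1)$. For $\beta=2$, such initial conditions were studied in \cite{CNV}. The Pearcey limit now holds for every $\beta$.

\subsection{Further questions}
We expect that $N^{-\varepsilon}$ can be replaced in \eqref{lindeberg} by any sequence tending to zero, and that the limit changes when a single point contributes a positive proportion of $s_4$. Neither statement is proven here. It would also be interesting to describe $\cP^\beta$ at a fixed time as the spectrum of a random differential operator, as is done at the edge in \cite{RRV}.

\end{document}
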